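\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remarks}[theorem]{Remarks}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ve}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\na}{\nabla}
\newcommand{\ti}{\tilde}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\dist}{\operatorname{dist}}

\title{On crystallization in three-dimensional Coulomb models\\ with spherical smeared nuclei}
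\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study $N$ identical, spherically symmetric, smeared nuclei in $\R^3$ which interact with their electrons through the Coulomb field. The positions of the nuclei are free.

We prove two results. i) In the Thomas--Fermi--Dirac--von Weizs\"acker model, the ground states converge locally to the face-centred cubic lattice as $N\to\infty$. This holds for an open set of nuclear densities which contains smooth nonnegative densities of compact support. No box, density or orientation is imposed. ii) In the fermionic Schr\"odinger--Poisson model, all thermodynamic limits of ground states are periodic under a radial Jellium condition.
\end{abstract}

\section{Introduction}

The crystallization conjecture asserts that the ground states of many identical particles become locally periodic as their number grows, see the review \cite{BL}. For classical particles in the plane it was proved by Heitmann and Radin \cite{HR} and by Theil \cite{Th}, for suitable classes of potentials. Flatley and Theil \cite{FT} obtained the face-centred cubic (fcc) lattice in space, using a three-body term.

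In models of electronic structure the forces between the nuclei are not prescribed. They result from the Coulomb law and from a minimization over the electrons. The thermodynamic limit for such models was constructed by Lieb and Simon \cite{LS} and by Catto, Le Bris and Lions \cite{CLL}, with the nuclei held on a given lattice. The question whether the nuclei choose a periodic arrangement by themselves is known as the crystal problem \cite{LBL,BL}. Blanc and Le Bris \cite{BLB} solved it for the Thomas--Fermi--von Weizs\"acker model on the line. To our knowledge, it has remained open for all rotation-invariant Coulomb models of this kind in three dimensions, with point or smeared nuclei.

Here we solve it for an open class of smeared nuclei. Let $\si$ be the radial charge density of one nucleus, with $\int\si=Z>0$. Let $Y$ be a family of $N$ points of $\R^3$, repetitions being allowed. The electron density is $u^2$, where
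\begin{equation}\label{adm}
u\in H^1(\R^3),\qquad u\ge0,\qquad \int u^2=ZN .
\end{equation}
The Thomas--Fermi--Dirac--von Weizs\"acker (TFDW) energy \cite{Lieb} is
\begin{equation}\label{E}
E(Y,u)=\int\big(c_W|\na u|^2+c_{TF}u^{10/3}-c_Du^{8/3}\big)+\frac12(\rho,G\rho),
\qquad \rho=\sum_{y\in Y}\si(\cdot-y)-u^2,
\end{equation}
where $G=(-\Delta)^{-1}$. It includes the self-energy of the nuclei, which does not depend on $Y$. We denote by $E_N$ its infimum over $Y$ and $u$.

We write $\jb x=(1+|x|^2)^{1/2}$ and fix a sufficiently large absolute integer $q$. Put
\[
\|\si\|_j=\max_{|\alpha|\le j}\,\sup_x\,\jb x^q|\partial^\alpha\si(x)|,
\]
and let $\cX_Z$ be the affine space of radial functions with $\|\si\|_6<\infty$ and $\int\si=Z$. The fcc lattice is
\[
L=\{n\in\Z^3:\ n_1+n_2+n_3\ \text{is even}\}.
\]
Its minimal distance is $\sqrt2$ and its cell has volume $2$. A \emph{copy} of $L$ is its image under an isometry.

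\begin{definition}
$Y$ is \emph{$t$-close} to a set $\Lambda$ in the ball $B(x,r)$ if there is an injection $\Lambda\cap B(x,r)\to Y$ which moves each point by at most $t$, and whose image contains all the nuclei of $B(x,r-1)$. The \emph{defect} $s(y)$ of a nucleus $y\in Y$ is the least $t\le s_0$ such that $Y$ is $t$-close in $B(y,6)$ to a copy $\Lambda_y\ni y$ of $L$. If there is no such $t$, then $s(y)=s_0$. Here $s_0>0$ is a small absolute constant. We put
\[
D(Y)=\sum_{y\in Y}s(y)^2 .
\]
\end{definition}

\begin{theorem}\label{tm}
Let $c_W,c_{TF},c_D,Z>0$. There is an open set $\cU\subset\cX_Z$, containing nonnegative functions of class $C_c^\infty$, with the following property. For every $\si\in\cU$ there exist $\ell,\nu,C>0$ and $e\in\R$ such that
\begin{equation}\label{main}
E(Y,u)\ge eN+\nu D(Y/\ell),\qquad E_N\le eN+CN^{2/3}
\end{equation}
for all $N$, all $Y$ and all $u$ satisfying \eqref{adm}. The number $e$ is the energy per nucleus of a periodic state with nuclei on $\ell L$.
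\end{theorem}

\begin{cor}\label{cor}
Let $\si\in\cU$ and $E(Y,u)\le E_N+N^{2/3}$. Then for all nuclei $y$, with at most $CN^{9/10}$ exceptions, $Y/\ell$ is $N^{-1/40}$-close to a copy of $L$ in $B(y/\ell,N^{1/40})$. In particular, suitable translates of such configurations converge locally, along a subsequence, to an fcc lattice.
\end{cor}

Our second result concerns fermionic electrons. Let $Z$ be an integer, and place $N=2n^3$ nuclei on the torus $\R^3/n\Z^3$. We regard $Y$ as an $n\Z^3$-periodic family in $\R^3$. Let $\psi$ be a normalized antisymmetric wave function of $ZN$ electrons, with density $\rho_\psi$. The Schr\"odinger--Poisson energy is
\begin{equation}\label{SP}
\frac12\|\na\psi\|^2+\frac12(\rho,G\rho),\qquad \rho=\sum_{y\in Y}\si(\cdot-y)-\rho_\psi .
\end{equation}
We write $\ti\si(k)=\int e^{ikx}\si(x)\,dx$.

\begin{theorem}\label{tf}
Let $\si>0$ be a radial Schwartz function with $\int\si=Z$. Assume that $\ti\si$ vanishes exactly on the spheres $|k|^2=8\pi^2j$, $j=1,2,\dots$, and that these zeros are simple. Such functions exist. Let $Y_n$ be the nuclei of any minimizer of \eqref{SP}, and let $g_n$ be any isometries of $\R^3$. Then the counting measures of $g_nY_n$ are vaguely precompact, and each of their limits as $n\to\infty$ is invariant under a lattice of rank three.
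\end{theorem}

Both proofs start from an idea of Komech and Kopylova \cite{KK}. Their Jellium condition says that $\ti\si$ vanishes at the nonzero points of the dual lattice. The nuclear charge of the crystal is then constant, and the excess energy is a sum of nonnegative terms. They add a Wiener condition, which makes the Hessian positive modulo the symmetries, and deduce the orbital stability of a given crystal on a fixed torus.

We use this idea to compare the crystal with all other configurations, uniformly in $N$. In Theorem \ref{tm} we take $\si=\si_1+\ve\si_2+O(\ve^2)$. The main part $\si_1$ satisfies the Jellium condition for every copy of $L$. It fixes the density of the nuclei and keeps the electrons almost uniform. The part $\si_2$, screened by these electrons, produces a pair energy which vanishes only if all squared distances are even integers. The two constraints together leave only the fcc lattice.

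The remaining terms are small, but they are linear in the strain, whereas the positive terms are quadratic. We show that their linear parts add up to a multiple of the total stretching of the bonds. We then cancel this multiple by the choice of the lattice constant. Theorem \ref{tf} uses the exact Jellium condition. There the counting measure of the nuclei turns out to be periodic under the free Schr\"odinger flow, and this allows us to apply Cohen's idempotent theorem.

\begin{remarks}
i) The densities in $\cU$ are specially constructed. They extend over several lattice spacings, so neighbouring nuclei overlap. Point nuclei are not covered, nor is the exact many-body Coulomb Hamiltonian.

ii) We do not need the infimum $E_N$ to be attained. Corollary \ref{cor} applies to minimizers whenever they exist.

iii) Theorem \ref{tf} does not identify the limiting crystal, and its hypothesis is not an open condition. The body-centred cubic lattice is one of the limits.
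\end{remarks}

Several ingredients have a history. S\"ut\H o \cite{Su} found periodic ground states for band-limited pair potentials; in general they coexist with nonperiodic ones. Effective pair potentials obtained by linear screening are standard in the theory of simple metals, and the design of radial potentials for a target structure is studied in \cite{CK}. The reduction of long-range strains to bond lengths in our Appendix follows the strategy of \cite{Th,EL,FT}. Cohen's theorem was applied to discrete measures by Meyer \cite{Me} and to tilings by Kolountzakis and Lagarias \cite{KL}; measures whose atoms have finitely many moduli were treated by Favorov \cite{Fa}. For the periodic TFDW model with fixed nuclei see \cite{Ri}, and for recent work on planar Wigner crystals see \cite{MS}.

Section 2 contains the notation and three geometric lemmas, and Section 3 defines the set $\cU$. Section 4 constructs the periodic states and gives the upper bound in \eqref{main}. The lower bound is proved in Section 5, and Theorem \ref{tf} in Section 6. The geometric lemmas are proved in the Appendix.

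\section{Normalization and admissible fields}

By \eqref{adm}, adding $c_D^2u^2/(4c_{TF})$ to the integrand of \eqref{E} only changes $e$. The local terms then form a complete square. Rescaling $u$, $x$ and the energy, we may assume that $Z=2$ and that the energy is
\begin{equation}\label{cE}
\cE(Y,u)=\int\big(A_1|\na u|^2+f(u)\big)+\frac12(\rho,G\rho),\qquad f(u)=\tfrac94A_2\,u^2(u^{2/3}-1)^2,
\end{equation}
with some $A_1,A_2>0$. Thus
\begin{equation}\label{f}
f(1)=f'(1)=0,\qquad f''(1)=2A_2,\qquad f(u)\ge c\,\dist(u,\{0,1\})^2\quad(u\ge0).
\end{equation}

We call $Y$ \emph{sparse} if each unit ball contains at most $M$ nuclei. The number $M$ is fixed in \eqref{M} below. For finite sparse $Y$ we put
\[
\om(x)=\sum_{y\in Y}\jb{x-y}^{-8},\qquad S(x)=\sum_{y\in Y}\jb{x-y}^{-8}s(y).
\]
These functions are bounded. Convolution with $\jb\cdot^{-8}$ increases them at most by a constant factor. By the Cauchy--Schwarz inequality,
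\begin{equation}\label{SD}
\int S^2/\om\le CD(Y).
\end{equation}

Let $\cO$ be the point group of $L$. If $s(y)<s_0$, let $R_y$ be the orthogonal map which best fits the twelve minimal vectors of $L$ to the vectors from $y$ to its twelve neighbours, in the sense of least squares. It is unique modulo $\cO$ and depends smoothly on these thirteen nuclei.

\begin{definition}
A \emph{basic field} is a function of one of the forms
\[
\sum_{y\in Y}\kappa(x-y)\quad(\kappa\ \text{radial}),\qquad
\sum_{y\in Y:\,s(y)<s_0}\kappa\big(R_y^{-1}(x-y)\big)\quad(\kappa\ \text{invariant under }\cO),
\]
where $\|\kappa\|_2<\infty$. An \emph{admissible field} is a function $H(z_1(x),\dots,z_j(x))$, where the $z_i$ are basic fields, $H$ is smooth and $H(0)=0$.
\end{definition}

These definitions also make sense for infinite sparse $Y$. Below, the constants attached to an admissible field depend only on $M$, $j$, the norms of the kernels, and the $C^4$ norm of $H$ on a cube containing the range of the basic fields.

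\begin{lemma}\label{lg}
There are absolute constants $c,C>0$ with the following property. Let $y\in Y$, $R\ge6$ and
\[
t_R(y):=\max\{s(y'):\ |y'-y|\le3R\}\le cR^{-2}.
\]
Then $Y$ is $CR^2t_R(y)$-close to $\Lambda_y$ in $B(y,R)$.
\end{lemma}

\begin{lemma}\label{lp}
If an admissible field $z$ vanishes identically for $Y=L$, then $|z|\le CS$ for every finite sparse $Y$.
\end{lemma}

A \emph{bond} is a pair of nuclei whose distance differs from $\sqrt2$ by less than $1/10$. We put
\[
\cB(Y)=\frac1{6\sqrt2}\sum_{\text{bonds }\{y,y'\}}\big(|y-y'|-\sqrt2\big).
\]

\begin{lemma}\label{ls}
Let $\mathcal F(Y)$ be either the integral of an admissible field, or a sum $\sum_{y,y'\in Y}\kappa(y-y')$ with radial $\kappa$. Let $h(\lambda)$ be its value per nucleus on the lattice $\lambda L$. Then $|h'(1)|\le C$, and
\begin{equation}\label{sum}
|\mathcal F(Y)-h(1)N-h'(1)\cB(Y)|\le CD(Y)
\end{equation}
for every sparse $Y$ with $N$ nuclei. In the second case $C=C(M)\|\kappa\|_2$.
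\end{lemma}

\section{Main assumptions}

The set $\cU$ is built from two radial Schwartz functions $\si_1$ and $\si_2$. We assume that $\si_1>0$, $\int\si_1=2$, and
\begin{equation}\label{J}
\textbf{Jellium condition:}\qquad \ti\si_1(k)>0\ \text{ for }|k|<1,\qquad \ti\si_1(k)=0\ \text{ for }|k|\ge1 .
\end{equation}
The nonzero vectors of the lattice dual to $L$ have length at least $\sqrt3\pi>2$. So the Poisson summation formula gives, for every copy $\Lambda$ of $L$ and all $\lambda$ near $1$,
\begin{equation}\label{flat}
\sum_{n\in\lambda\Lambda}\si_1(x-n)\equiv\lambda^{-3}.
\end{equation}
We fix an integer $M\ge10$ such that
\begin{equation}\label{M}
M\min_{|x|\le3}\si_1(x)\ge4 .
\end{equation}
We also fix a radial Schwartz function $\eta$ with $\ti\eta=1$ for $|k|\le1$ and $\ti\eta=0$ for $|k|\ge2$. Then $\eta*\si_1=\si_1$.

The second condition takes the place of the Wiener condition of \cite{KK}. Let $W$ be a radial Schwartz function such that
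\begin{equation}\label{W}
W\ge0,\qquad \ti W>0,\qquad \{W=0\}=\{x:\ |x|^2\in\{2,4,6,\dots\}\},
\end{equation}
and such that its second radial derivative is positive at each zero. The linear response of the electrons is described by
\[
\alpha(k)=A_1|k|^2+A_2,\qquad K(k)=\frac{\alpha(k)}{2(2+|k|^2\alpha(k))}.
\]
Let $0\le\chi\le1$ be a smooth radial cutoff which equals $1$ for $1/2\le|k|\le k_0$, and vanishes near $0$ and for $|k|\ge2k_0$. We take its derivatives bounded uniformly in $k_0\ge2$. We assume
\begin{equation}\label{R}
\textbf{Rigidity condition:}\qquad \ti\si_2=\chi\sqrt{\ti W/K}.
\end{equation}
Thus $\ti\si_2\ge0$ and $\int\si_2=0$. Splitting $(1-\chi^2)\ti W$ into its parts on $|k|\le1/2$ and on $|k|\ge k_0$, we obtain
\begin{equation}\label{split}
K\ti\si_2^2=\ti W-\ti\si_1^2\,\ti b-\ti W_\infty
\end{equation}
with radial Schwartz functions $b$ and $W_\infty$. The number $\delta:=\|W_\infty\|_2$ tends to zero as $k_0\to\infty$. Finally, we put
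\begin{equation}\label{U}
\cU=\{\si\in\cX_2:\ \|\si-\si_1-\ve\si_2\|_6<\ve^2\}.
\end{equation}

\begin{lemma}\label{lex}
The functions $\si_1$, $W$ and $\chi$ can be chosen so that, for each $k_0$ and all sufficiently small $\ve>0$, the set $\cU$ contains a nonnegative function of class $C_c^\infty$.
\end{lemma}

\begin{proof}
Let $\gamma\ge0$ be a smooth radial function which is positive exactly for $|k|<1/2$. Define $\beta$ by $\ti\beta=\gamma*\gamma$. Then $\beta\ge0$ and $\beta(0)>0$. The function
\[
\si_1(x)=c\sum_{j\ge1}e^{-j^{1/4}}\beta(x/j)
\]
is a Schwartz function satisfying \eqref{J}. A term with $j\approx C\jb x$ shows that
\begin{equation}\label{tail}
\si_1(x)\ge c\,e^{-C|x|^{1/4}}.
\end{equation}

Next, let $w=\gamma*\gamma$, now regarded as a function of $x$. It is supported in the unit ball, and $\ti w\ge0$. Put
\[
W(x)=e^{-|x|^2}\sin^2(\pi|x|^2/2)+C'\sum_{j\ge1}e^{-j}w(jx).
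\]
The Fourier transform of the first term has Gaussian decay. That of the series is at least $ce^{-C|k|}$. Hence \eqref{W} holds for large $C'$.

The function $\sqrt{\ti W/K}$ is real analytic. We take $\chi$ in the Gevrey class of order $2$. Then $\ti\si_2$ belongs to this class and has compact support, so $|\si_2(x)|\le Ce^{-c|x|^{1/2}}$. By \eqref{tail}, $\si_1+\ve\si_2>0$ for small $\ve$. It remains to cut this function off smoothly at a large radius and to normalize its integral.
\end{proof}

The parameters are chosen in the following order: first $\si_1$ and $W$, then $k_0$, then a number $\tau_0$, and last $\ve$. The constants $C_0$ and $C_1$ depend only on $\si_1$ and $W$. The constants $c$ and $C$ may also depend on $A_1,A_2,k_0,\tau_0$. None of them depends on $\ve$, $\si\in\cU$, $N$, $Y$ or $u$.

\section{Periodic states}

\subsection{The lattice constant}

Fix $\si\in\cU$. The nuclei will crystallize on $aL$, where
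\[
a=1+\tau\ve^2,\qquad |\tau|\le\tau_0,
\]
and $\tau$ is determined in Section \ref{sH}. We take $a$ as the new unit of length and divide the energy by $a^5$. This preserves the form \eqref{cE}, with $A_1$, $f$ and $\si$ replaced by
\begin{equation}\label{dil}
A_1^a=a^{-4}A_1,\qquad f_a=a^{-2}f,\qquad \si^a=\si(a\,\cdot)=\si_1+\ve\si_2+\ve^2\si_3 .
\end{equation}
Here $\|\si_3\|_6\le C$ by \eqref{U}. Since $\int\si^a=2a^{-3}$, we have $\int\si_3=-6\tau+O(\ve^2)$. We use these units until the end of Section 5, and keep the notation $\cE$.

For a sparse configuration we put $m_j=\sum_y\si_j(\cdot-y)$. Let $U_1$ and $\Phi_1$ be the basic fields of the first form whose kernels have the Fourier transforms $\ti\si_2/(2+|k|^2\alpha)$ and $2K\ti\si_2$. For every configuration they satisfy
\begin{equation}\label{lin}
-A_1\Delta U_1+A_2U_1=\Phi_1,\qquad -\Delta\Phi_1=m_2-2U_1 .
\end{equation}

\subsection{The periodic solution}

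In this subsection $Y=L$, so that $m_1\equiv1$. A bar denotes the mean over a cell.

\begin{lemma}\label{lper}
For small $\ve$ the system
\begin{equation}\label{EL}
-2A_1^a\Delta U+f_a'(U)=2\Phi U,\qquad -\Delta\Phi=1+\ve m_2+\ve^2m_3-U^2
\end{equation}
has an $L$-periodic, $\cO$-invariant solution
\[
U^L=1+\ve U_1+\ve^2U_2^L,\qquad \Phi^L=\ve\Phi_1+\ve^2\Phi_2^L .
\]
The functions $U_2^L$ and $\Phi_2^L$ are bounded in $C^4$ and depend continuously on $\tau$. Moreover,
\begin{equation}\label{mean}
\overline{\Phi_2^L}=-\tfrac32A_2\tau+c_*+O(\ve),
\end{equation}
where $c_*$ does not depend on $\tau$, $\tau_0$ or $\si$.
\end{lemma}

\begin{proof}
The linearization of \eqref{EL} at $U=1$, $\Phi=0$, $\ve=0$ is the system \eqref{lin}. The determinant of its symbol is $2+|k|^2\alpha(k)\ge c\jb k^4$. Hence it is an isomorphism from $H^7\times H^7$ onto $H^5\times H^5$ on $\R^3/L$. The implicit function theorem gives the solution and its expansion. The solution is $\cO$-invariant by local uniqueness.

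Averaging \eqref{EL} over a cell, we find at order $\ve^2$
\[
2A_2\overline{U_2^L}+\tfrac12f'''(1)\overline{U_1^2}=2\overline{\Phi_2^L}+2\overline{\Phi_1U_1}+O(\ve),\qquad
2\overline{U_2^L}+\overline{U_1^2}=\overline{m_3}+O(\ve).
\]
This gives \eqref{mean}, because $\overline{m_3}=-3\tau+O(\ve^2)$.
\end{proof}

The energy of this state per nucleus is
\begin{equation}\label{e}
e=\int_{\R^3/L}\Big(A_1^a|\na U^L|^2+f_a(U^L)+\frac12|\na\Phi^L|^2\Big)=O(\ve^2).
\end{equation}

\subsection{The upper energy estimate}

Fix an $\cO$-invariant function $\zeta\ge0$ with $\sqrt\zeta\in C_c^\infty$ and $\sum_{n\in L}\zeta(\cdot-n)\equiv1$.

\begin{lemma}\label{lup}
For each $N$ there is a neutral state with $N$ nuclei and $\cE\le eN+CN^{2/3}$.
\end{lemma}

\begin{proof}
Let $Y$ consist of $N$ points of $L$ nearest to the origin, and let $\Omega$ be the centred ball of volume $2N$. Put
\[
u=U^L\Big(\sum_{y\in Y}\zeta(\cdot-y)\Big)^{1/2}.
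\]
This function is Lipschitz, uniformly in $N$. It equals $1_\Omega U^L$ outside a bounded neighbourhood of $\partial\Omega$. So the local terms of $\cE$ agree with those in $eN$ up to $O(N^{2/3})$.

The total charge is $\rho=\sum_{y\in Y}\rho_0(\cdot-y)$, where $\rho_0=\si^a-\zeta(U^L)^2$. By \eqref{EL}, $\int\rho_0=0$. The harmonic moments of $\rho_0$ of degrees $1$, $2$ and $3$ vanish by $\cO$-invariance. Hence $G\rho_0=O(\jb x^{-5})$ and $\na G\rho_0=O(\jb x^{-6})$.

The sum of the translates of $G\rho_0$ over the whole of $L$ is periodic and has the same Laplacian as $\Phi^L$. So it has the same gradient. Therefore
\[
\na G\rho=1_\Omega\na\Phi^L+O\big(\jb{\dist(x,\partial\Omega)}^{-3}\big),
\]
and the Coulomb terms also agree up to $O(N^{2/3})$.
\end{proof}

\section{The lower energy estimate}

Let $(Y,u)$ be any neutral state. Let $Y''$ consist of the nuclei $y$ for which $B(y,2)$ contains more than $M$ nuclei. The remaining nuclei form a sparse configuration $Y'$. Their numbers are $N''$ and $N'$.

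In this section the quantities $\om,S,D,\cB$ and all admissible fields refer to $Y'$. For $Y''$ we put
\[
m''=\sum_{y\in Y''}\si^a(\cdot-y),\qquad m_1''=\sum_{y\in Y''}\si_1(\cdot-y),\qquad \om''=\sum_{y\in Y''}\jb{\cdot-y}^{-8}.
\]
Then $0\le m_1''\le C\om''$ and $|m''-m_1''|\le C\ve\om''$.

\subsection{The expansion of the energy}

Let $U_2$ and $\Phi_2$ be the basic fields of the second form with kernels $\zeta U_2^L$ and $\zeta\Phi_2^L$. Define
\[
U=1+\ve U_1+\ve^2U_2,\qquad \Phi=\ve\Phi_1+\ve^2\Phi_2 .
\]
For the configuration $L$ these fields are $U^L$ and $\Phi^L$. In general $|U-1|+|\Phi|\le C\ve\om$. Consider the residuals
\[
r_1=-2A_1^a\Delta U+f_a'(U)-2\Phi U,\qquad r_2=\Delta\Phi+1+\ve m_2+\ve^2m_3-U^2 .
\]
Their terms of order $\ve$ cancel by \eqref{lin}. So $\ve^{-2}r_1$ and $\ve^{-2}r_2$ are admissible fields with uniform bounds. They vanish for the configuration $L$, and Lemma \ref{lp} gives
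\begin{equation}\label{res}
|r_1|+|r_2|\le C\ve^2S .
\end{equation}

Put $v=u-U$ and $\varphi=G\rho-\Phi$. Far from the nuclei $v$ is close to $-1$. We have
\[
\frac12(\rho,G\rho)=(\rho,\Phi)-\frac12\|\na\Phi\|^2+\frac12\|\na\varphi\|^2 .
\]
Expanding in $v$, we obtain the identity
\begin{equation}\label{id}
\cE=\cH+\int\Phi m''+\int r_1v+\int\Big(A_1^a|\na v|^2+F+\frac12|\na\varphi|^2\Big),
\end{equation}
where
\begin{align}
\cH&=\int\Big(A_1^a|\na U|^2+f_a(U)+\Phi(m_1+\ve m_2+\ve^2m_3-U^2)-\frac12|\na\Phi|^2\Big),\label{H}\\
F&=f_a(U+v)-f_a(U)-f_a'(U)v-\Phi v^2.\notag
\end{align}
The term $\cH$ depends only on $Y'$.

If $|v|$ is below a small fixed constant, then $F\ge cv^2$, since $f''(1)>0$. Otherwise $F\ge f_a(u)-C\ve\om v^2$. By \eqref{f}, in both cases
\[
F\ge c\,\dist(v,\{0,-1\})^2-C\ve\om v^2 .
\]
Accordingly we introduce
\[
g=|\na v|^2+\dist(v,\{0,-1\})^2+|\na\varphi|^2,\qquad \cG=\int g .
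\]
Then \eqref{id}, \eqref{res} and \eqref{SD} imply
\begin{equation}\label{low1}
\cE\ge\cH+c\,\cG-C\ve N''-C\ve\int\om v^2-C\ve^3D .
\end{equation}

\subsection{The null set of the leading terms}

The two conditions of Section 3 lead to the nonnegative quantities
\[
J=\int\om\,(m_1-1)^2,\qquad \cW=\sum_{y\ne y'}W(y-y').
\]
The sum runs over ordered pairs of different nuclei of $Y'$.

\begin{lemma}\label{lc}
We have $D\le C_1(J+\cW)$.
\end{lemma}

\begin{proof}
i) Let $X\ni0$ be an infinite sparse configuration with $m_1\equiv1$ and $\cW=0$. We show that $X$ is a copy of $L$.

By \eqref{W}, the points of $X$ are distinct and their squared distances are even integers. Hence their scalar products are integers. So every vector of the group $L'$ generated by $X$ has even squared length. The identity $m_1\equiv1$ shows that $X$ has density $1/2$. Thus $L'$ is a lattice with minimal distance at least $\sqrt2$ and cell volume at most $2$.

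By Gauss's theorem on the densest lattice packing of spheres \cite{CS}, such a lattice is a copy of $L$. Now \eqref{flat} gives $\sum_{n\in L'\setminus X}\si_1(x-n)\equiv0$. Since $\si_1>0$, we get $X=L'$.

ii) For $y\in Y'$, let $I_R(y)$ be the sum of $\int_{B(y,R)}(m_1-1)^2$ and of the terms of $\cW$ with both nuclei in $B(y,R)$. Sparse configurations form a compact set under local convergence, and $m_1$ is continuous on this set. So i) has the following consequence. For each $t>0$ there are $R\ge8$ and $\theta>0$ such that $I_R(y)<\theta$ implies $s(y)<t$.

Fix a small $t$, and suppose that $s(y)<t$. The distances between the nuclei matched with $\Lambda_y\cap B(y,6)$ are then close to nondegenerate zeros of $W$. So they differ from their lattice values by at most $CI_R(y)^{1/2}$. A finite set which spans $\R^3$ affinely is, up to an isometry, a locally Lipschitz function of its distances. Hence $s(y)^2\le CI_R(y)$.

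The same bound is trivial if $I_R(y)\ge\theta$. It remains to sum over $y$.
\end{proof}

\subsection{The positivity of the electronic remainder}

\begin{lemma}\label{le}
For small $\ve$,
\begin{equation}\label{el}
N''+\int\om v^2\le C\cG,\qquad J\le C\cG+C\ve^4D,\qquad \|\na m_1\|^2\le CJ .
\end{equation}
\end{lemma}

\begin{proof}
Put $\Gamma=\jb\cdot^{-4}*g$ and $V=\jb\cdot^{-8}*v^2$. Then
\[
\int\Gamma+\sum_{y\in Y'}\Gamma(y)\le C\cG .
\]
By the Poincar\'e inequality, the mean $\bar v$ of $v$ over $B(x,1)$ is within $C\Gamma(x)^{1/2}$ of a number $i(x)\in\{0,-1\}$. Also, for $R\ge1$,
\[
\int_{B(x,R)}(v-\bar v)^2\le CR^3\int_{B(x,R)}|\na v|^2\le CR^7\Gamma(x).
\]
Summing over dyadic $R$, we obtain
\begin{equation}\label{well}
\int\jb{x-x'}^{-8}\big(v(x')-i(x)\big)^2dx'\le C\Gamma(x).
\end{equation}

The Poisson equation reads
\[
-\Delta\varphi=m_1+m''-1+r_2-(2Uv+v^2).
\]
Convolving it with $\eta$ and using \eqref{res}, we get
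\begin{equation}\label{poi}
m_1+m_1''-1=\eta*(2Uv+v^2)+O(\Gamma^{1/2}+\ve^2S+\ve\om'').
\end{equation}
For $i\in\{0,-1\}$ we have $2Ui+i^2=i+O(\ve)$. So \eqref{well} gives
\begin{equation}\label{poi2}
|m_1+m_1''-1-i|\le C(\ve+\Gamma^{1/2}+\Gamma+\ve\om'').
\end{equation}

i) It follows from \eqref{poi2} that $(m_1+m_1''-2)_+\le C(\Gamma+\ve\om'')$. By \eqref{M}, we have $m_1+m_1''\ge4$ on the unit balls centred at $Y''$. On their union the positive part is therefore at least $m_1''/2$, and its integral is at least $cN''$. Thus $cN''\le C\cG+C\ve N''$, and $N''\le C\cG$.

ii) Let $y\in Y'$. If $i(y)=0$, then $V(y)\le C\Gamma(y)$ by \eqref{well}. If $i(y)=-1$, then $V(y)\le C(1+\Gamma(y))$. In the latter case \eqref{poi2} and $m_1(y)\ge\si_1(0)$ give $1\le C(\Gamma(y)+\om''(y))$. Hence
\[
\int\om v^2=\sum_{y\in Y'}V(y)\le C(\cG+N'')\le C\cG .
\]

iii) The convolution in \eqref{poi} is $O(V^{1/2}+V)$. Since $m_1$ is bounded, it follows that
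\[
(m_1-1)^2\le C(V+\Gamma+\ve^4S^2+\om'').
\]
We multiply by $\om$, integrate, and use i), ii) and \eqref{SD}. This proves the bound for $J$.

iv) Put $Q=|\na\eta|*(m_1-1)^2$. Since $\na m_1=\na\eta*(m_1-1)$, we have $|\na m_1|^2\le CQ$. If $\om(x)$ is below a small constant, then $m_1\le1/2$ on $B(x,1)$. In that case $Q(x)\ge c$, while $|\na m_1(x)|\le C\om(x)$. So $|\na m_1|^2\le C\om Q$ everywhere. Finally, $\int\om Q\le CJ$.
\end{proof}

\subsection{The energy of the nuclei}\label{sH}

\begin{lemma}\label{lH}
Let $k_0$ and then $\tau_0$ be sufficiently large, and let $\ve$ be sufficiently small. For every $\si\in\cU$ there is $\tau\in[-\tau_0,\tau_0]$ such that, for all finite sparse $Y'$,
\begin{equation}\label{HH}
\cH\ge eN'+\ve^2\cW-C\ve J-(C_0\delta+C\ve)\ve^2D .
\end{equation}
\end{lemma}

\begin{proof}
i) We separate the term $\int\Phi(m_1-1)$ in \eqref{H} and expand the rest in $\ve$. The coefficient of $\ve^2$ is
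\[
\int\Big(A_1|\na U_1|^2+A_2U_1^2+\Phi_1(m_2-2U_1)-\frac12|\na\Phi_1|^2\Big)=\frac12\int\Phi_1m_2
\]
by \eqref{lin}. This is a sum over all ordered pairs of nuclei, including the diagonal. Its kernel has the Fourier transform $K\ti\si_2^2$. By \eqref{split},
\begin{equation}\label{H1}
\cH=\ve^2\Big(W(0)N'+\cW-\int m_1(b*m_1)-\sum_{y,y'}W_\infty(y-y')\Big)+\ve^3\mathcal F+\int\Phi(m_1-1).
\end{equation}
After an integration by parts in the gradient terms, $\mathcal F$ is the integral of an admissible field with uniform bounds.

ii) Put $P=\int m_1(m_1-1)$. We have $\int m_1=2N'$ and $|\ti b(k)-\ti b(0)|\le C|k|^2$. So the last bound in \eqref{el} gives
\[
\int m_1(b*m_1)=\ti b(0)(P+2N')+O(J).
\]
Next, $\int\Phi_1=0$ because $\ti\si_2(0)=0$. Also $\int\Phi_1m_1\ge0$, because $K\ti\si_2\ti\si_1\ge0$.

Finally, $m_1-1=\eta*(m_1-1)$, so that
\[
\int\Phi_2(m_1-1)=\overline{\Phi_2^L}\,P+\int\big(\eta*\Phi_2-\overline{\Phi_2^L}\,m_1\big)(m_1-1).
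\]
The field in the first bracket is admissible. It vanishes for the configuration $L$, since $\ti\eta$ vanishes at the nonzero points of the dual lattice. By Lemma \ref{lp} and \eqref{SD}, the last integral is $O(\sqrt{DJ})$, which is $O(\ve D+\ve^{-1}J)$.

Thus, with $p=\overline{\Phi_2^L}-\ti b(0)$,
\begin{equation}\label{H2}
\cH\ge\ve^2\big(W(0)-2\ti b(0)\big)N'+\ve^2\cW
+\ve^2\Big[pP-\sum_{y,y'}W_\infty(y-y')+\ve\mathcal F\Big]-C\ve J-C\ve^3D .
\end{equation}

iii) We apply Lemma \ref{ls} to the three terms in the square brackets. Note that $P=\sum_{y,y'}(\si_1*\si_1)(y-y')-2N'$. By \eqref{flat}, its value per nucleus on $\lambda L$ is $2(\lambda^{-3}-1)$.

The identity \eqref{H1} also holds per cell for the configuration $L$. In that case $\cH=e$, $\cW=0$ and $m_1\equiv1$, so step ii) loses nothing. Hence the terms proportional to $N'$ add up to $eN'$.

The coefficient of $\ve^2\cB$ is
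\[
\pi(\tau)=-6p+\pi_1(\tau),\qquad |\pi_1(\tau)|\le C(M)\delta+C\ve .
\]
It is independent of $Y'$ and continuous in $\tau$. We take $k_0$ so large that $C(M)\delta\le1$, and $\tau_0$ so large that $\frac32A_2\tau_0\ge|c_*-\ti b(0)|+2$. By \eqref{mean}, the numbers $\pi(\pm\tau_0)$ have opposite signs for small $\ve$. We choose $\tau$ with $\pi(\tau)=0$.

Then $\cB$ disappears from \eqref{H2}. Moreover, $|p|\le C(M)\delta+C\ve$. So the three errors in \eqref{sum} add up to at most $(C_0\delta+C\ve)D$. This proves \eqref{HH}.
\end{proof}

\subsection{Crystallization}

\begin{proof}[Proof of Theorem \ref{tm}]
We increase $k_0$, if necessary, so that $C_0\delta\le1/(4C_1)$. We then choose $\tau$ by Lemma \ref{lH}. Combining \eqref{low1}, \eqref{el} and \eqref{HH}, we obtain for small $\ve$
\[
\cE\ge eN'+\ve^2(J+\cW)+cN''-(C_0\delta+C\ve)\ve^2D .
\]
By Lemma \ref{lc}, and since $e=O(\ve^2)$,
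\[
\cE\ge eN+\frac{\ve^2}{2C_1}D(Y')+\frac c2N'' .
\]
A nucleus of $Y'$ has the same defect in $Y$ as in $Y'$, unless it lies within distance $7$ of $Y''$. Hence $D(Y)\le D(Y')+CN''$. This gives the first inequality of \eqref{main} in the present units.

The second inequality is Lemma \ref{lup}, and the assertion about $\cU$ is Lemma \ref{lex}. It remains to undo the changes of units.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We may assume that $\ell=1$ and that $N$ is large. By \eqref{main}, $D(Y)\le CN^{2/3}$. Put $R=N^{1/40}$ and $t=cR^{-3}$ with small $c$.

At most $Ct^{-2}N^{2/3}$ nuclei have a defect larger than $t$. The other nuclei are at mutual distances at least $1$. So $t_R(y)>t$ for at most
\[
CR^3t^{-2}N^{2/3}\le CN^{9/10}
\]
nuclei $y$. Lemma \ref{lg} applies to all the rest.
\end{proof}

\section{Fermionic ground states}

Here we prove Theorem \ref{tf}. We use the frequency $\xi=k/2\pi$ and write $\hat\mu(\xi)=\int e^{2\pi i\xi x}d\mu(x)$. Then $\hat\si$ vanishes on the spheres $|\xi|^2=2,4,6,\dots$.

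An example is a multiple of $\si_1+\ve\si'$ with small $\ve$, where
\[
\hat\si'(\xi)=|\xi|^{-2}e^{-|\xi|^2}\sin(\pi|\xi|^2/2).
\]
It has the required zeros by \eqref{J}. It is positive by \eqref{tail}, since $\si'$ has Gaussian decay.

\subsection{Reduction to the Jellium identity}

The nonzero vectors dual to the lattice $\Z^3\cup(\Z^3+(\frac12,\frac12,\frac12))$ lie on these spheres. So the nuclear charge of this lattice is constant. A Slater determinant of plane waves also has constant density. Hence the two terms of \eqref{SP} can be minimized simultaneously, as in \cite{KK}.

Consequently, every minimizer has $\rho=0$, and its wave function belongs to the lowest eigenspace of the kinetic energy. In this eigenspace all modes inside the Fermi sphere are filled, and all modes outside it are empty. The sphere itself carries $O(n^2)$ modes. Therefore
\[
\sum_{y\in Y_n}\si(x-y)=\rho_\psi(x)=2Z+O(1/n)
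\]
uniformly in $x$.

Since $\si>0$, the number of nuclei in a unit ball is uniformly bounded. This gives precompactness. Every limit $\mu$ satisfies $\si*\mu\equiv2Z$. So Theorem \ref{tf} follows from the next proposition.

\subsection{Periodicity}

\begin{proposition}
Let $\mu=\sum_ym(y)\delta_y$, where the $m(y)$ are nonnegative integers. If $\si*\mu\equiv2Z$, then $\mu$ is invariant under a lattice of rank three.
\end{proposition}

Let $\mathcal A$ be the algebra of Fourier transforms of finite measures on the Bohr compactification of $\R^3$. By weak compactness, it is closed under pointwise limits of sequences which are bounded in norm. We use Cohen's theorem \cite{Co}, \cite[Chapter 3]{Ru} in the following form: \emph{every integer-valued function in $\mathcal A$ is a finite integer combination of indicators of cosets of subgroups of $\R^3$.}

\begin{proof}
i) The measure $\mu$ is uniformly bounded on unit balls, and $\hat\si\hat\mu=2Z\delta_0$. The quotient $(e^{i\pi|\xi|^2}-1)/\hat\si(\xi)$ is smooth and vanishes at $0$. Hence
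\begin{equation}\label{tal}
e^{i\pi|\xi|^2}\hat\mu=\hat\mu .
\end{equation}
The multiplier $e^{i\pi|\xi|^2}$ acts by convolution with $c\,e^{-i\pi|x|^2}$, where $|c|=1$. Expanding $|x-y|^2$, we can write \eqref{tal} as
\[
\hat\mu_1=c^{-1}e^{i\pi|\cdot|^2}\mu,\qquad\text{where}\quad \mu_1=e^{-i\pi|\cdot|^2}\mu .
\]
So $\hat\mu_1$ is a measure whose variation is uniformly bounded on unit balls.

Take $h\in C_c^\infty$ with $h(0)=1$. The functions $\mu_1*h(\cdot/\theta)$, $0<\theta<1$, are then bounded in $\mathcal A$. As $\theta\to0$ they converge pointwise to $e^{-i\pi|x|^2}m(x)$. Multiplying this function by its conjugate, we get $m^2\in\mathcal A$. Since $m\ge0$ takes finitely many values, it is a polynomial in $m^2$. Thus $m\in\mathcal A$.

We apply Cohen's theorem and collect commensurable subgroups. This gives
\[
m=m^{(1)}+\dots+m^{(r)} .
\]
Here $m^{(j)}\ne0$ is integer-valued, invariant under a group $H_j$, and supported on finitely many cosets of $H_j$. No two of these groups are commensurable.

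ii) We show that every $H_j$ is a lattice of rank three. Write $H\preceq H'$ if $H\cap H'$ has finite index in $H$, and let $H_j$ be minimal for this order.

Each other group $H_i$ meets infinitely many cosets of $H_j$. Only finitely many classes modulo $H_j$ can preserve a nonempty finite union of such cosets. So we can choose $h_i\in H_i$, one after another, such that the product $T$ of the differences with steps $h_i$, $i\ne j$, satisfies
\[
Tm=Tm^{(j)}\ne0 .
\]
This function is $H_j$-invariant and has locally finite support. Hence $H_j$ is discrete.

If $H_j$ had rank less than three, the support of $\widehat{T\mu}$ would contain a line. This is impossible, because by \eqref{tal} it lies in $\{|\xi|^2\in2\Z\}$. Thus all minimal groups are lattices of rank three.

Now subtract the corresponding functions from $m$. The rest still has locally finite support. If any groups remained, a minimal one among them would be discrete by the same argument. But it would contain a lattice of rank three with infinite index, which is impossible.

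iii) For $i\ne j$ the lattice $H_i\cap H_j$ has rank less than three. So each coset of $H_j$ contains a point where $m=m^{(j)}$. Hence $m^{(j)}\ge0$.

The Fourier transform of the corresponding measure is $\sum_{\xi\in H_j^*}P_j(\xi)\delta_\xi$. Here $P_j$ is a trigonometric polynomial, and $d_j=P_j(0)>0$ is the density of this measure. We have $\sum_jd_j=2$.

We claim that $\xi\in H_j^*$ and $P_j(\xi)\ne0$ imply $|\xi|^2\in2\Z$. This follows from \eqref{tal} if $\xi$ belongs to no other lattice $H_i^*$. The remaining points have density zero in $H_j^*$.

For general $\xi$, the almost periods of $P_j$ have positive density in $H_j^*$. So there is $h\in H_j^*$ such that the points $\xi+h$, $\xi+2h$, $\xi+3h$ avoid both the zeros of $P_j$ and the other lattices. The claim follows from
\[
|\xi|^2=3|\xi+h|^2-3|\xi+2h|^2+|\xi+3h|^2 .
\]

iv) Let $B$ be the centred ball of radius $1/\sqrt2$, and let $w=|\hat1_B|^2$. Then $w\ge0$, $w(0)=|B|^2$, $\int w=|B|$, and $\hat w(\xi)=0$ for $|\xi|\ge\sqrt2$. Take a point $x$ with $m^{(j)}(x)\ge1$. By iii) and the Poisson summation formula,
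\[
|B|^2\le\sum_ym^{(j)}(y)\,w(x-y)=d_j|B| .
\]
So $d_j\ge|B|=\sqrt2\pi/3>1$. Since $\sum_jd_j=2$, we conclude that $r=1$.
\end{proof}

\appendix
\section{Geometry of almost perfect configurations}

\begin{proof}[Proof of Lemma \ref{lg}]
Put $t=t_R(y)$. Let $y',y''$ be nuclei with defects at most $t$ and $|y'-y''|\le2$. Take a regular tetrahedron of edge $\sqrt2$ in $\Lambda_{y'}$ with a vertex at $y'$. Its vertices are within $2t$ of four points of $\Lambda_{y''}$. These points form a congruent tetrahedron, since the distances in $L$ form a discrete set. Such a tetrahedron generates its copy of $L$ affinely. Hence $\Lambda_{y''}=g\Lambda_{y'}$ for an isometry $g$ with
\begin{equation}\label{step}
|gx-x|\le Ct\jb{x-y'} .
\end{equation}

Every direction makes an angle of at most $\pi/4$ with a minimal vector of $L$. So if $s(y')<s_0$ and $|x-y'|\ge2$, then one of the twelve neighbours of $y'$ is closer to $x$ by at least $1/3$.

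Thus, for $x\in B(y,R)$, a chain of $O(R)$ neighbours in $B(y,2R)$ leads from $y$ to a nucleus within distance $2$ of $x$. We compose the isometries \eqref{step} along this chain. It follows that $Y$ is $CR^2t$-close to $\Lambda_y$ in $B(x,3)$. If $CR^2t<1/10$, all these local matchings send a lattice point to its nearest nucleus. So they agree with each other.
\end{proof}

In the next two proofs $R$ runs over the powers of $2$ starting from $8$.

\begin{proof}[Proof of Lemma \ref{lp}]
Let $y$ be a nucleus nearest to $x$, and let $d=|x-y|$. If $s(y)=s_0$, then $S(x)\ge s_0\jb d^{-8}$, while $|z(x)|\le C\jb d^{3-q}$. This settles that case. If $s(y)<s_0$, then $d<2$ by the preceding proof.

The field $z$ vanishes for the configuration $\Lambda_y$. So it suffices to compare the values at $x$ of each basic field for $Y$ and for $\Lambda_y$. Split its kernel by radial cutoffs into pieces supported in $B(0,R)$, with $C^1$ norms $O(R^{-q})$.

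If $t_{2R}(y)\le cR^{-2}$, then Lemma \ref{lg} bounds the difference for one piece by $CR^{6-q}t_{2R}(y)$. Otherwise the same bound follows from sparseness. Finally, $t_{2R}(y)\le CR^8S(x)$. The sum over $R$ converges for large $q$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{ls}]
i) We first write $\mathcal F$ as a sum of site energies. For a pair sum this is immediate. For an admissible field we write $H(z)=\sum_iz_iH_i(z)$. We assign to $y$ the integral of $\sum_iz_{i,y}H_i(z)$, where $z_{i,y}$ is the term of $z_i$ indexed by $y$.

Cut all kernels off smoothly at radius $R$, and take the differences of the resulting site energies for successive $R$. Then
\[
\mathcal F=\sum_R\sum_{y\in Y}h_R(y).
\]
The term $h_R(y)$ depends only on the nuclei in $B(y,r)$, where $r=2R+7$. It is bounded by $CR^{q_0-q}$, with an absolute constant $q_0$.

Suppose that the nuclei in $B(y,r+1)$ are the points $y+Q(n+w_n)$, $n\in L$, where $Q$ is orthogonal and $\max|w_n|$ is below a small absolute constant. Then $h_R(y)$ is a function $\check h(w)$ whose first two derivatives obey the same bound. This function is invariant under $\cO$ and under rigid motions of the nuclei.

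We now fix $R$ and normalize these bounds to $1$. It suffices to prove \eqref{sum} for $\sum_yh_R(y)$, with a constant bounded by an absolute power of $r$. The sum over $R$ then converges for large $q$.

ii) The linear form $l=d\check h(0)$ vanishes on infinitesimal rigid motions. For a bond $\beta=\{n,n'\}$ of $L$, put
\[
e_\beta(w)=(n-n')\cdot(w_n-w_{n'})/\sqrt2 .
\]
The bonds of $L$ are the edges of a tiling of $\R^3$ by regular tetrahedra and octahedra. Both polyhedra are infinitesimally rigid, and adjacent tiles share a triangle. Following chains of $O(r)$ tiles, we see that $w$ differs in $B(0,r+1)$ from an infinitesimal rigid motion by at most $Cr^2\max|e_\beta(w)|$. The maximum is taken over the bonds in $B(0,2r)$.

By the Hahn--Banach theorem,
\[
l=\sum_{\beta\subset B(0,2r)}c_\beta e_\beta,\qquad \sum_\beta|c_\beta|\le Cr^2 .
\]
Averaging over $\cO$, we may assume that the coefficients are $\cO$-invariant. Put $\bar c=\sum_\beta c_\beta$. The choice $w_n=n$ shows that the derivative of $\check h$ under dilation is $\sqrt2\,\bar c$.

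iii) Put $t(y)=t_{10r}(y)$. Call $y$ \emph{regular} if $t(y)\le cr^{-2}$, where $c$ is small. By sparseness, $\sum_yt(y)^2\le Cr^3D$. So at most $Cr^7D$ nuclei are not regular.

For regular $y$, Lemma \ref{lg} labels the surrounding nuclei by points of $L$, with $|w_n|\le Cr^2t(y)$. Let $\beta(y)$ be the bond of $Y$ labelled by $\beta$, and let $|\beta(y)|$ be its length. Then $|\beta(y)|-\sqrt2=e_\beta(w)+O(r^4t(y)^2)$. By Taylor's formula,
\begin{equation}\label{tay}
h_R(y)=\check h(0)+\sum_\beta c_\beta\big(|\beta(y)|-\sqrt2\big)+O\big(r^6t(y)^2\big).
\end{equation}

We sum \eqref{tay} over the regular nuclei, and collect the terms which contain a given bond of $Y$. Suppose that all nuclei within distance $3r$ of this bond are regular. By the proof of Lemma \ref{lg}, their labellings differ by symmetries of $L$. So the coefficient of the bond is the sum of $c_\beta$ over all translates of one bond of $L$. The group $\cO$ permutes the six classes of translates transitively. Hence this coefficient is $\bar c/6$.

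There are at most $Cr^{10}D$ other bonds, and their coefficients are $O(r^5)$. Therefore
\[
\sum_{y\in Y}h_R(y)=\check h(0)N+\sqrt2\,\bar c\,\cB(Y)+O(r^{15}D),
\]
which is the required estimate.
\end{proof}

\end{document}
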